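\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Real}{\operatorname{Real}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rf}{\mathcal{R}^{\mathrm{Ric}=0}}
\newcommand{\Mf}{\mathcal{M}^{\mathrm{Ric}=0}}
\newcommand{\Tf}{\mathcal{T}^{\mathrm{Ric}=0}}
\newcommand{\unit}{\mathrm{unit}}

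\title[Universality for Ricci-flat moduli]{The homotopy types of moduli spaces of Ricci-flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite connected simplicial complex is homotopy equivalent to the full moduli space of Ricci-flat metrics on a closed manifold with finite fundamental group. In particular, every finitely presented group is the fundamental group of such a moduli space. The same holds for nonnegative Ricci curvature and for nonnegative scalar curvature. The manifolds are free quotients of products of real Calabi--Yau intersections of quadrics. An equivariant rigidity theorem and Smith theory classify all their Ricci-flat metrics and identify the moduli space, up to a Euclidean factor, with the realization space of an oriented matroid. Mn\"ev's universality theorem then gives the result.
\end{abstract}

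\maketitle

\section{Introduction}
\label{sec:introduction}

We ask how complicated the moduli space of Ricci-flat metrics on a closed manifold can be. Wei recently showed that, for the Enriques manifold, its components are simply connected \cite{Wei}. We show that there is no such restriction in higher dimensions: every finite connected homotopy type occurs, even among manifolds with finite fundamental group.

For a closed smooth manifold $M$, write $\Rf(M)$ for the set of Ricci-flat metrics on $M$, equipped with the $C^\infty$ topology. The moduli space and the metric Teichm\"uller space are the topological quotients
$$\Mf(M):=\Rf(M)/\Diff(M),\qquad\Tf(M):=\Rf(M)/\Diff_0(M).$$
The subscript $\unit$ indicates the restriction to metrics of volume one.

\begin{theorem}[Main theorem]
\label{thm:main}
Let $K$ be a nonempty finite connected simplicial complex. There is a closed connected orientable smooth manifold $M$, whose fundamental group is a finite elementary abelian $2$-group, such that
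$$\Mf_\unit(M)\simeq K.$$
Every metric of nonnegative scalar curvature on $M$ is Ricci-flat. Hence the moduli spaces of metrics on $M$ with $\mathrm{Ric}\geq0$ and with $\mathrm{scal}\geq0$ are also homotopy equivalent to $K$.
\end{theorem}

The volume normalization can be omitted. The theorem concerns the whole moduli space, which we determine up to homeomorphism in Theorem~\ref{thm:moduli}.

\begin{corollary}
\label{cor:main}
Every finitely presented group is the fundamental group of $\Mf_\unit(M)$ for some closed manifold $M$ with finite fundamental group. Every finite simply connected complex is homotopy equivalent to each component of $\Tf_\unit(M)$ for some such $M$.
\end{corollary}

Earlier work computes particular moduli spaces or detects particular classes in them. Simple connectivity is known for flat tori by Tuschmann and Wiemeler \cite{TW}, for the K3 manifold with orbifold metrics included by Degen \cite{Degen}, and for the Enriques manifold by Wei \cite{Wei}. Garc\'ia showed that the moduli space of a flat three-manifold is contractible or homotopy equivalent to a circle \cite{Garcia}. Tuschmann and Wiemeler also found nontrivial higher rational homotopy in moduli spaces of Ricci-flat and of nonnegatively Ricci curved metrics on products with tori \cite{TW}. In the $G_2$ setting, Crowley, Goette and Hertl found a component of a Teichm\"uller-type moduli space with nontrivial second homotopy group \cite{CGH}.

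Our source of arbitrary homotopy types is Mn\"ev's theorem on oriented matroids \cite{Mnev,Shor}. The idea of transporting it to other moduli problems is familiar from the work of Kapovich--Millson \cite{KM98} and Vakil \cite{Vakil}. The idea of dividing a Calabi--Yau manifold by both holomorphic and anti-holomorphic involutions goes back to Hitchin's quotient of a K3 surface \cite{Hitchin4}.

Let $n\geq4$ be even. A generic subspace $L\subset\R^{2n+2}$ of dimension $n+1$ defines a Calabi--Yau $n$-fold
$$X_L:=\{[z]\in\C\PP^{2n+1}\mid(z_1^2,\ldots,z_{2n+2}^2)\in L\otimes\C\}.$$
These are the Kummer covers of hyperplane arrangements studied in \cite{Terasoma,GSSZ}; see also \cite{BPS,Uludag}. Sign changes of the coordinates and complex conjugation generate a group $G\cong(\Z/2)^{2n+2}$ acting on $X_L$. The sign changes keep the equations diagonal, and conjugation keeps them real. The discriminant therefore has real codimension one, and it confines $L$ to the realization space of an oriented matroid. Since $G$ does not act freely, we add further factors of the same kind, with Euclidean realization spaces, and set
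$$M:=(X_{L_1}\times\cdots\times X_{L_k})/G.$$
The additional factors make the action free and remove all symmetries of the parameter space. The isometry group is then constant along the moduli space. In contrast with \cite{Wei}, stabilizers impose no relations on its fundamental group.

The main work is to account for every Ricci-flat metric on $M$. The $\widehat A$-genus forces the lift of such a metric to be a product of $k$ Calabi--Yau metrics, but initially it gives only cohomological information about the factors. We prove that this information, together with the group action, forces each factor to be an intersection of diagonal quadrics. The oriented matroid records which anti-holomorphic involutions have fixed points on a factor. We recover it from the action on cohomology modulo two.

The dimension of $M$ depends on $K$, and the construction needs a nontrivial fundamental group. We leave open whether simply connected manifolds suffice.

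Section~\ref{sec:matroids} prepares the realization spaces. Section~\ref{sec:quadrics} studies the manifolds $X_L$ and proves their equivariant rigidity. Section~\ref{sec:quotients} computes the moduli space of a free quotient. In Section~\ref{sec:proof-main} we choose the factors and deduce the main theorem.

\section{Generic subspaces and realization spaces}
\label{sec:matroids}

\subsection{Oriented matroids}

Let $a,b\geq1$. An $a$-dimensional subspace of $\R^{a+b}$ or $\C^{a+b}$ is \emph{generic} if all its Pl\"ucker coordinates are nonzero. Equivalently, any $a$ coordinate functions are linearly independent on it. Thus a nonzero vector in it has at most $a-1$ vanishing coordinates.

For a real generic subspace $L$, let $\omega(L)$ be the list of signs of its Pl\"ucker coordinates, taken up to a common sign. These lists are the realizable uniform oriented matroids of rank $a$ on $a+b$ elements. We consider no other oriented matroids. A \emph{tope} of $L$ is an element of $\{\pm1\}^{a+b}$ that is the sign vector of a point of $L$. Two generic subspaces have the same oriented matroid if and only if they have the same topes \cite[Chapter~3]{BLSWZ}. The realization space is
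$$\Real(\omega):=\{L\mid\omega(L)=\omega\}/\R_{>0}^{a+b},$$
where the group rescales the coordinates.

A generic $L$ is the row space of a unique matrix $(I_a\mid A)$. Up to fixed signs, its Pl\"ucker coordinates are $1$ and the minors of $A$. Rescaling the coordinates rescales the rows and columns of $A$. Hence only scalars stabilize $L$, and each orbit has a unique \emph{normalized} representative, for which the first row and first column of $A$ have entries $\pm1$. This identifies $\Real(\omega)$ with an open subset of $\R^{(a-1)(b-1)}$. Up to fixed signs, its coordinates are the cross ratios
\begin{equation}
\label{eq:cross}
\frac{A_{pq}A_{11}}{A_{p1}A_{1q}},\qquad p,q\geq2.
\end{equation}
These are unchanged by complex rescalings of the coordinates as well. The orthogonal complement $L^\perp$ is the row space of $(-A^{\mathsf T}\mid I_b)$. It is therefore generic, and
$$\Real(\omega(L^\perp))\cong\Real(\omega(L)).$$

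\subsection{Universality in prescribed rank}

We use the following form of Mn\"ev's theorem \cite{Mnev,Shor}; see \cite[Theorem~8.6.6]{BLSWZ} and \cite[Theorem~1(iii)]{AP}.

\begin{theorem}[Mn\"ev]
\label{thm:mnev}
Let $V\subset\R^d$ be a nonempty set defined by finitely many strict polynomial inequalities with integer coefficients. There is a uniform oriented matroid $\omega$ of rank three with $\Real(\omega)\simeq V$.
\end{theorem}

The usual statement does not divide by rescalings, which changes the realization space only by a Euclidean factor. Every nonempty finite complex $K$ is homotopy equivalent to such a set $V$. Indeed, embed $K$ in $\R^d$ and choose a compact smooth regular neighbourhood $\{\varphi\geq0\}$, with $0$ a regular value of $\varphi$, inside an open ball of integer radius. Approximate $\varphi$ in $C^1$ on the closed ball by a rational polynomial $f$, and let $V$ be the part of the open ball where $f>0$.

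The rank and the number of elements can be increased by the standard method of lexicographic extensions; compare \cite[Section~8.2]{BLSWZ} and \cite{AP}.

\begin{lemma}[Adding rows and columns]
\label{lem:extension}
Let $\omega$ have rank $a$ on $a+b$ elements, and let $a'\geq a$, $b'\geq b$. There is an oriented matroid $\omega'$ of rank $a'$ on $a'+b'$ elements such that
$$\Real(\omega')\cong\Real(\omega)\times\R^d$$
for some $d\geq0$.
\end{lemma}

\begin{proof}
By transposition and induction, it suffices to add one column to $A$. Adjoin the column $(1,\varepsilon,\ldots,\varepsilon^{a-1})^{\mathsf T}$. Each new minor is a polynomial in $\varepsilon$ whose lowest coefficient is, up to a fixed sign, either $1$ or a minor of $A$. For small $\varepsilon>0$ its sign depends only on $\omega$. This defines $\omega'$ and shows that deletion of the last column gives a surjection $\Real(\omega')\to\Real(\omega)$.

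The fibre over a normalized matrix $A$ is a subset of $\R^{a-1}$ defined by finitely many strict affine inequalities, whose coefficients are continuous in $A$. A partition of unity gives a continuous section. After translating by this section, the fibre is $\{u\mid\lambda_\alpha(A,u)<1\text{ for all }\alpha\}$, with each $\lambda_\alpha$ continuous and linear in $u$. Put $N:=\max(0,\max_\alpha\lambda_\alpha)$. Then
$$(A,u)\longmapsto\bigl(A,u/(1-N(A,u))\bigr)$$
is a homeomorphism onto $\Real(\omega)\times\R^{a-1}$, with inverse $(A,v)\mapsto(A,v/(1+N(A,v)))$.
\end{proof}

\section{Real intersections of diagonal quadrics}
\label{sec:quadrics}

\subsection{The manifolds and their fixed sets}

From now on, $n\geq4$ is even and $m:=2n+2$. Unless stated otherwise, generic subspaces have dimension $n+1$ and lie in $\R^m$ or $\C^m$. For a generic $\Lambda\subset\C^m$ and $I\subset\{1,\ldots,m\}$, put
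$$X_\Lambda:=\{[z]\in\C\PP^{m-1}\mid(z_1^2,\ldots,z_m^2)\in\Lambda\},\qquad X_\Lambda^I:=X_\Lambda\cap\bigcap_{j\in I}\{z_j=0\}.$$
For a real subspace $L$, write $X_L:=X_{L\otimes\C}$. Let $h$ be the hyperplane class.

\begin{lemma}
\label{lem:basic}
The set $X_\Lambda^I$ is a smooth complete intersection of $n+1$ quadrics of dimension $n-|I|$ if $|I|\leq n$, and is empty otherwise. The manifold $X_\Lambda$ is simply connected, has trivial canonical bundle, and satisfies
$$h^n[X_\Lambda]=2^{n+1},\qquad\widehat A(X_\Lambda)=2,\qquad H^0(X_\Lambda,\mathcal O(1))=\bigoplus_{j=1}^m\C z_j.$$
Its integral cohomology is torsion free. For $0\leq q\leq2n$ and $q\neq n$, the group $H^q(X_\Lambda;\Z)$ is infinite cyclic if $q$ is even and zero if $q$ is odd. Moreover, $H^2(X_\Lambda;\Z)=\Z h$.
\end{lemma}

\begin{proof}
Write $\Lambda$ as the kernel of an $(n+1)\times m$ matrix $(b_{pj})$. A nonzero vector of $\Lambda$ has at least $n+2$ nonzero entries. Thus any $n+1$ columns of this matrix are independent, and each point of $X_\Lambda$ has at least $n+2$ nonzero coordinates. At a point of $X_\Lambda^I$, the Jacobian $(2b_{pj}z_j)_{j\notin I}$ therefore has rank $n+1$. This proves the first assertion. The others follow from adjunction, the Lefschetz hyperplane theorem, and the cohomology of line bundles on a complete intersection. In particular, $\widehat A(X_\Lambda)=\chi(\mathcal O)=2$, because $n$ is even.
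\end{proof}

Let $e_j$ change the sign of $z_j$, and let $c$ be complex conjugation on $\C\PP^{m-1}$. Define
$$D:=\langle e_1,\ldots,e_m\rangle\cong(\Z/2)^{m-1},\qquad G:=D\times\langle c\rangle\cong(\Z/2)^m.$$
Let $\eta:G\to\{\pm1\}$ be the character with kernel $D$. For $s\in\{\pm1\}^m$, let $e_s\in D$ be given by the diagonal matrix with entries $s_j$. The group $G$ acts on $X_L$ for every real generic $L$.

Every element of $D$ has the form $\prod_{j\in I}e_j$ with $|I|\leq n+1$. Its fixed set on $X_L$ is $X_L^I$, since the complement of $I$ has more than $n$ elements. The remaining elements of $G$ detect the oriented matroid.

\begin{lemma}[Real points and topes]
\label{lem:real-points}
The involution $ce_s$ has a fixed point on $X_L$ if and only if $s$ is a tope of $L$. In that case its fixed set $F$ satisfies $\dim H^*(F;\F_2)\geq2^{n+1}$.
\end{lemma}

\begin{proof}
A point is fixed if and only if it has a representative $z$ with $s_j\overline z_j=z_j$ for all $j$. Thus a fixed point exists if and only if the cone
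$$C:=\{x\in L\mid s_jx_j\geq0\text{ for all }j\}$$
is nonzero. The coordinate functions vanishing at a nonzero point of $L$ are independent on $L$. A nonzero point of $C$ can therefore be perturbed to a point of $L$ with sign vector $s$. This proves the first assertion.

Suppose that $C\neq0$. Since $C$ contains no line, it has an extreme ray, spanned by a vector $x$. The set $I$ of vanishing coordinates of $x$ has exactly $n$ elements. Then $X_L^I$ consists of the $2^{n+1}$ points $[z]$ with $z_j^2=x_j$ for all $j$, and all these points lie in $F$. They form the fixed set of the $2$-group $\langle e_j\mid j\in I\rangle$ acting on the closed manifold $F$. The Smith inequality gives the bound.
\end{proof}

\subsection{Models and their types}

For a real generic $L$ and $\rho\in\Aut(G)$, let $X(L,\rho)$ be the complex manifold $X_L$ on which $\gamma\in G$ acts as $\rho(\gamma)$. We call $X(L,\rho)$ a \emph{model}. Its \emph{character} $\eta\circ\rho$ describes the action on $h$. For $t>0$, let $g_{L,t}$ be the Ricci-flat K\"ahler metric with K\"ahler class $th$ \cite{Yau}. By uniqueness, this metric is $G$-invariant.

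The \emph{type} of $X(L,\rho)$ is the pair $\tau=(\mathsf R,\mathsf F)$ of subsets of $G$ given by
\begin{align*}
\mathsf R&:=\rho^{-1}\{e_1,\ldots,e_m\},\\
\mathsf F&:=\{\gamma\mid\gamma\text{ acts anti-holomorphically with a fixed point}\}.
\end{align*}
The type determines the character, since $\mathsf R$ generates its kernel. An automorphism $\theta$ of $G$ acts on types by $\theta\tau:=(\theta\mathsf R,\theta\mathsf F)$.

\begin{lemma}[Models of a given type]
\label{lem:models}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item A model of the same type as $X(L,\rho)$ is equivariantly biholomorphic to $X(L',\rho)$ for some $L'$ with $\omega(L')=\omega(L)$.
\item There is an equivariant isometry from $(X(L,\rho),g_{L,t})$ to $(X(L',\rho),g_{L',t'})$ if and only if $t=t'$ and $L'\in\R_{>0}^m\cdot L$. The equivariant self-isometries of $(X(L,\rho),g_{L,t})$ are the elements of $G$.
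\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $X(L_0,\rho_0)$ be the given model. The automorphism $\rho\rho_0^{-1}$ permutes the $e_j$ and sends $c$ to some $ce_s$. Let $\mu$ be the corresponding permutation of coordinates, followed by multiplication of $z_j$ by $\sqrt{-1}$ whenever $s_j=-1$. Conjugation by $\mu$ induces $\rho\rho_0^{-1}$ on $G$. Hence $\mu$ maps $X(L_0,\rho_0)$ equivariantly onto $X(L',\rho)$, where $L'$ arises from $L_0$ by a signed permutation. Equality of the sets $\mathsf F$ and Lemma~\ref{lem:real-points} show that $L'$ and $L$ have the same topes.

For (ii), an isometry gives $t=t'$ by comparing volumes. It pulls $h$ back to $\pm h$ and preserves harmonic forms, so it preserves the K\"ahler form up to sign. After composing with $c$ if necessary, it is holomorphic. By Lemma~\ref{lem:basic}, it is then induced by a matrix $\mu$.

Since $X_L$ is connected and spans $\C\PP^{m-1}$, equivariance implies that $\mu$ commutes with $G$ on $\C\PP^{m-1}$. Thus $\mu$ preserves the fixed hyperplane of each $e_j$ and is diagonal. Commutation with $c$ allows us to take $\mu$ real. Squaring the coordinates gives $L'=\mu^2L$. If $L'=L$, then $\mu^2$ is scalar and $\mu$ represents an element of $D$. Conversely, every real invertible diagonal matrix $\mu$ gives an equivariant isometry from $X_L$ to $X_{\mu^2L}$.
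\end{proof}

\subsection{Recovering the type from cohomology}

\begin{proposition}[Cohomological recognition]
\label{prop:recognition}
The group $G$ acts faithfully on the cohomology of a model. The graded $G$-module $H^*(X(L,\rho);\Z)$ determines the type of the model.
\end{proposition}

\begin{proof}
We describe $\mathsf R$ and $\mathsf F$ in terms of this module, and may assume $\rho=\operatorname{id}$ while doing so. The subgroup $D$ is the kernel of the action on $H^2$.

Let $E_d$ be the Euler characteristic of a smooth $d$-dimensional complete intersection of $n+1$ quadrics. It is $2^{n+1}$ times the coefficient of $h^d$ in $(1+h)^{d+n+2}(1+2h)^{-n-1}$. Writing this coefficient as a residue and substituting $u=h/(1+h)$ gives $\sum_dE_du^d=2^{n+1}(1-u)^{-2}(1+u)^{-n-1}$. Equivalently,
$$\sum_{d\geq0}(-1)^dE_du^d=\frac{2^{n+1}}{(1-u^2)^2(1-u)^{n-1}}.$$
The coefficients on the right are positive and strictly increasing. Set $E_{-1}:=0$. The Lefschetz number of $\prod_{j\in I}e_j$, for $|I|\leq n+1$, is the Euler characteristic $E_{n-|I|}$ of its fixed set. Thus only the identity of $D$ has Lefschetz number $E_n$, which proves faithfulness. The $e_j$ are exactly the elements of $D$ with Lefschetz number $E_{n-1}$, which determines $\mathsf R$.

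For $\gamma\in G\setminus D$ with fixed set $F$, put
$$\beta(\gamma):=\dim_{\F_2}\frac{\ker(1+\gamma)}{\operatorname{im}(1+\gamma)}\quad\text{on }H^n(X_L;\Z)\otimes\F_2=H^n(X_L;\F_2).$$
We claim that $F$ is empty if and only if $\beta(\gamma)\leq n$. Consider the Borel spectral sequence of $\langle\gamma\rangle$ with the generator $w\in H^1(\Z/2;\F_2)$ inverted. It consists of graded vector spaces over the graded field $\F_2[w,w^{-1}]$, and its second page is given by Tate cohomology:
$$E_2^{p,q}=\widehat H^p(\langle\gamma\rangle;H^q(X_L;\F_2)).$$
By the localization theorem, its limit has rank $\dim H^*(F;\F_2)$; see \cite{AlldayPuppe}, and \cite{DK} for its use in real algebraic geometry. The row $q=n$ has rank $\beta(\gamma)$. By Lemma~\ref{lem:basic}, the other rows have total rank $n$.

If $F$ is nonempty, Lemma~\ref{lem:real-points} gives $\beta(\gamma)\geq2^{n+1}-n>n$. If $F$ is empty, the limit vanishes. Every differential joins two different rows and reduces their ranks by the same amount. The row $q=n$ can therefore disappear only if $\beta(\gamma)\leq n$. This proves the claim and determines $\mathsf F$.
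\end{proof}

\subsection{Equivariant rigidity}

The next result recognizes a model from numerical data and the presence of the group. Nothing is assumed about the fixed sets or about the base locus of the polarization.

\begin{theorem}[Rigidity of the models]
\label{thm:rigidity}
Let $Y$ be a connected projective manifold of dimension $n$ with trivial canonical bundle. Assume that $\operatorname{Pic}(Y)=\Z H$, where $H$ is ample and
$$H^n=2^{n+1},\qquad h^0(Y,H)=m.$$
Let $G$ act faithfully on $Y$ by holomorphic and anti-holomorphic maps. Assume that the subgroup $G^+$ of holomorphic elements has index two, and that its action lifts to a linear action on $H$. Then $Y$ is equivariantly biholomorphic to a model.
\end{theorem}

\begin{proof}
Let $\pi:Y\to Z:=Y/G^+$ be the quotient map. The variety $Z$ is normal and projective with quotient singularities, hence $\mathbb Q$-factorial and klt. Since $G^+$ has exponent two, its point stabilizers act trivially on the fibres of $H^{\otimes2}$. Thus $H^{\otimes2}=\pi^*A$ for an ample line bundle $A$ on $Z$, and
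$$A^n=\frac{2^n\cdot2^{n+1}}{|G^+|}=1.$$

Choose a basis $s_1,\ldots,s_m$ of $H^0(Y,H)$ consisting of eigenvectors for $G^+$, and put $R_j:=\operatorname{div}(s_j)$. The invariant section $s_j^2$ descends to a section $\ell_j$ of $A$, with divisor $B_j$. Every prime divisor on $Z$ has positive integral degree with respect to $A$, and $A^{n-1}\cdot B_j=1$. Hence $B_j$ is a prime divisor.

The inertia group of $\pi$ along a prime divisor is cyclic, so its order is at most two. The equality $\pi^*B_j=2R_j$ therefore shows that $R_j$ is reduced and that $\pi$ ramifies along it. The $B_j$ are distinct, because no two of the $s_j$ are proportional. The ramification divisor consequently contains $R_1+\cdots+R_m$, and is linearly equivalent to $rH$ with $r\geq m$. Since $K_Y$ is trivial, the Hurwitz formula gives the numerical equivalence
$$-K_Z\equiv\frac r2A,\qquad\frac r2\geq n+1.$$

For $j\geq-n$, the divisor $jA-K_Z$ is ample. The Kawamata--Viehweg vanishing theorem \cite{KollarMori} gives $\chi(Z,A^{\otimes j})=h^0(Z,A^{\otimes j})$ for these $j$. The Hilbert polynomial of $A$ thus vanishes at $-1,\ldots,-n$ and equals one at zero. It is therefore $\binom{j+n}{n}$, and $h^0(Z,A)=n+1$. By a theorem of Kobayashi and Ochiai \cite[Theorem~1.1]{KO}, an $n$-dimensional projective variety with an ample line bundle of degree one and $n+1$ independent sections is a projective space. Hence
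$$(Z,A)\cong(\C\PP^n,\mathcal O(1)),$$
and the $B_j$ are hyperplanes.

Near a point $y\in Y$, choose coordinates in which the stabilizer of $y$ in $G^+$ acts diagonally. A component of $R_j$ through $y$ is fixed pointwise by a nontrivial element of this stabilizer, so it is locally a coordinate hyperplane. Different $R_j$ have no common component. Thus at most $n$ of them contain $y$. It follows that no $n+1$ of the hyperplanes $B_j$ meet, so any $n+1$ of the $\ell_j$ are independent. The image $\Lambda$ of
$$(\ell_1,\ldots,\ell_m):H^0(Z,A)^*\longrightarrow\C^m$$
is therefore generic, and the $s_j$ have no common zero. We obtain a morphism
$$f:=[s_1:\cdots:s_m]:Y\longrightarrow X_\Lambda,\qquad f^*\mathcal O(1)=H.$$
It is finite, and it has degree one because $H^n=h^n[X_\Lambda]$. Since $X_\Lambda$ is smooth and connected, $f$ is an isomorphism. Under $f$, the group $G^+$ acts faithfully by sign changes of the coordinates. Comparing orders identifies it with $D$.

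Finally, choose $\gamma\in G\setminus G^+$. This anti-holomorphic map preserves the linear system of the ample generator, so it is induced by an antilinear automorphism of $\C^m$. It commutes with every $e_j$, and hence has the form $[z_j]\mapsto[u_j\overline z_j]$. Since $\gamma^2=1$, we may assume that $|u_j|=1$ for all $j$. Dividing each $z_j$ by a square root of $u_j$ turns $\gamma$ into $c$. In these coordinates $\Lambda$ is invariant under conjugation, so $\Lambda=L\otimes\C$ for a real generic $L$. The resulting identification of $G$ with $D\times\langle c\rangle$ is the required automorphism $\rho$.
\end{proof}

\section{Ricci-flat metrics on free quotients}
\label{sec:quotients}

Fix models $X_i=X(L_i,\rho_i)$, for $1\leq i\leq k$, with types $\tau_i$ and oriented matroids $\omega_i:=\omega(L_i)$. Throughout this section, assume that the diagonal action of $G$ on their product is free, and put
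$$X:=X_1\times\cdots\times X_k,\qquad M:=X/G.$$
Then $\pi_1(M)\cong G$. The manifold $M$ is orientable, because anti-holomorphic maps preserve orientation in even complex dimension. The hyperplane classes $h_1,\ldots,h_k$ form a basis of $H^2(X;\Z)$.

\subsection{The de Rham decomposition}

We recall three facts about a closed simply connected spin manifold with nonzero $\widehat A$-genus and a metric of nonnegative scalar curvature.
\begin{enumerate}[label=(\alph*)]
\item The Lichnerowicz formula gives a nonzero parallel spinor, and the metric is Ricci-flat \cite{HitchinSpinors}.
\item If the metric is irreducible, its holonomy group is $\mathrm{SU}(2d)$ with $d\geq2$, or $\mathrm{Sp}(d)$ with $d\geq1$, or $\mathrm{Spin}(7)$. The absolute value of the $\widehat A$-genus is $2$, $d+1$, or $1$, respectively \cite{Wang}, \cite[Section~3.6]{Joyce}.
\item For holonomy $\mathrm{Sp}(d)$, the top power form on $H^2$ is a nonzero multiple of $q^d$, where $q$ is a nondegenerate quadratic form in $b_2\geq3$ variables \cite{Beauville,Fujiki}.
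\end{enumerate}

\begin{proposition}[Splitting]
\label{prop:splitting}
Every metric $g$ of nonnegative scalar curvature on $X$ is Ricci-flat. Its de Rham decomposition has the form
$$(X,g)=Y_1\times\cdots\times Y_k,$$
where $Y_i$ has holonomy $\mathrm{SU}(n)$ and $H^2(Y_i;\Z)=\Z h_i$ as a subgroup of $H^2(X;\Z)$.
\end{proposition}

\begin{proof}
The manifold $X$ is spin and $\widehat A(X)=2^k$, so $g$ is Ricci-flat. Let $Y_1,\ldots,Y_l$ be its de Rham factors. They are closed, simply connected and spin, and their $\widehat A$-genera are nonzero. Let $P_a$ be the top power form on $H^2(Y_a;\R)$. Computing the top power form of $X$ from both product decompositions gives
$$\prod_{a=1}^lP_a=\text{const}\cdot\prod_{i=1}^kx_i^n,$$
where the constant is nonzero and the $x_i$ are the coordinates dual to the $h_i$.

Every $P_a$ is therefore a nonconstant product of linear forms. In particular $b_2(Y_a)\geq1$, so $l\leq k$. A nondegenerate quadratic form in at least three variables is irreducible, so (c) excludes the holonomy groups $\mathrm{Sp}(d)$. Now (b) gives
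$$2^k=\prod_{a=1}^l|\widehat A(Y_a)|\leq2^l.$$
Hence $l=k$, every factor has special unitary holonomy, and every $b_2(Y_a)$ equals one.

Each $P_a$ is then a multiple of a power of one linear form. By unique factorization, after renumbering, this form is $x_a$ and the exponent is $n$. Thus $Y_a$ has real dimension $2n$ and $H^2(Y_a;\R)=\R h_a$. The integral statement follows because $H^2(X;\Z)=\bigoplus_aH^2(Y_a;\Z)$.
\end{proof}

\subsection{Classification of the metrics}

\begin{proposition}[Every metric is a product of models]
\label{prop:classification}
Let $g$ be the lift to $X$ of a Ricci-flat metric on $M$. Then $G$ acts factorwise on the de Rham decomposition, and $Y_i$ is equivariantly isometric to $(X(L_i',\rho_i),g_{L_i',t_i})$ for some $t_i>0$ and some $L_i'$ with $\omega(L_i')=\omega_i$.
\end{proposition}

\begin{proof}
An isometry permutes the de Rham factors. Since $G$ preserves each line $\R h_i$, it preserves each factor and acts by products of isometries. Give $Y_i$ the parallel complex structure for which $h_i$ is a positive multiple of the K\"ahler class. Then $Y_i$ is projective with trivial canonical bundle, and $\operatorname{Pic}(Y_i)$ is generated by an ample bundle $H_i$ of class $h_i$. The subgroup $G_i^+:=\ker(\eta\circ\rho_i)$ acts holomorphically on $Y_i$, and the other elements act anti-holomorphically. We verify the remaining hypotheses of Theorem~\ref{thm:rigidity}.

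Inclusion of a slice followed by projection gives maps
$$f_i:X_i\longrightarrow X\longrightarrow Y_i,\qquad f_i':Y_i\longrightarrow X\longrightarrow X_i.$$
Both preserve $h_i$. Their degrees are therefore positive integers with product one, and $H_i^n=2^{n+1}$. Maps of degree one are split injective on integral cohomology. Since this applies in both directions, $f_i^*$ is an isomorphism. Any two slices are homotopic, so $f_i^*$ is $G$-equivariant:
\begin{equation}
\label{eq:modules}
H^*(Y_i;\Z)\cong H^*(X_i;\Z)\quad\text{as graded $G$-modules}.
\end{equation}
By Proposition~\ref{prop:recognition}, the action on $Y_i$ is faithful.

The $\widehat A$-class of the complete intersection $X_a$ is a polynomial $Q(h_a)$ with $Q(0)=1$. Hence the $\widehat A$-class of $X$ is $\prod_aQ(h_a)$. A slice $Y_i$ has trivial normal bundle, and $h_a$ restricts to zero on it for $a\neq i$. The $\widehat A$-class of $Y_i$ is therefore $Q(h_i)$. Kodaira vanishing and Riemann--Roch give
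$$h^0(Y_i,H_i)=\bigl(e^{h_i}Q(h_i)\bigr)[Y_i]=\bigl(e^{h_i}Q(h_i)\bigr)[X_i]=m.$$

To lift the action, let $\mathcal E_i$ be the smooth complex line bundle on $X$ obtained by pulling back $\mathcal O(1)$ from $X_i$. The homomorphism $\{\pm1\}^m\to D$ splits, so the action of $G_i^+$ on $X$ lifts to $\mathcal E_i$. Fix such a lift and an invariant Hermitian metric. The $g$-harmonic representative $\kappa_i$ of $h_i$ is $G_i^+$-invariant, and is the pullback of a multiple of the K\"ahler form of $Y_i$. By averaging, choose an invariant unitary connection $\nabla$ on $\mathcal E_i$ with curvature $-2\pi\sqrt{-1}\,\kappa_i$.

Since $X$ is simply connected, $(\mathcal E_i,\nabla)$ is isomorphic to the pullback of $H_i$ with the Chern connection of this curvature. The sections of $H_i$ are then the sections of $\mathcal E_i$ that are parallel along the fibres of $X\to Y_i$. Thus the action descends to $H_i$. It preserves the connection and is therefore holomorphic.

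Theorem~\ref{thm:rigidity} now identifies $Y_i$ with a model. By \eqref{eq:modules} and Proposition~\ref{prop:recognition}, this model has type $\tau_i$. Lemma~\ref{lem:models}(i) puts it in the form $X(L_i',\rho_i)$ with $\omega(L_i')=\omega_i$. Uniqueness of the Ricci-flat metric in a K\"ahler class completes the proof.
\end{proof}

\subsection{The moduli space}

Call the family $X_1,\ldots,X_k$ \emph{asymmetric} if the types $\tau_i$ are pairwise distinct and only the identity of $\Aut(G)$ preserves the set $\{\tau_1,\ldots,\tau_k\}$.

\begin{theorem}[The moduli space of a free quotient]
\label{thm:moduli}
Suppose that the family is asymmetric and that every $\Real(\omega_i)$ is connected. Then
$$\Mf(M)\cong\prod_{i=1}^k\bigl(\Real(\omega_i)\times\R_{>0}\bigr),\qquad\Mf_\unit(M)\cong\prod_{i=1}^k\Real(\omega_i)\times\R^{k-1}.$$
The projection $\Tf_\unit(M)\to\Mf_\unit(M)$ is a covering map.
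\end{theorem}

\begin{proof}
Let $\mathcal P:=\prod_i(\Real(\omega_i)\times\R_{>0})$. Using normalized representatives, a point $p=(L_i',t_i)_i\in\mathcal P$ defines a Riemannian $G$-manifold
$$(X_p,g_p):=\prod_{i=1}^k\bigl(X(L_i',\rho_i),g_{L_i',t_i}\bigr).$$
Each factor varies in a smooth proper family over $\Real(\omega_i)$, which is equivariantly locally trivial by Ehresmann's theorem. Since the bases are connected, $X_p$ is equivariantly diffeomorphic to $X$ by a product of diffeomorphisms. In such local trivializations, $g_p$ depends continuously on $p$ in the $C^\infty$ topology, by the implicit function theorem for the complex Monge--Amp\`ere equation. We obtain a continuous map
$$\Phi:\mathcal P\longrightarrow\Mf(M),\qquad p\longmapsto[(X_p,g_p)/G].$$
It is surjective by Proposition~\ref{prop:classification} and Lemma~\ref{lem:models}(ii).

\smallskip
\emph{Injectivity.} An isometry $X_p/G\to X_{p'}/G$ lifts to an isometry $f:X_p\to X_{p'}$ with $f\gamma=\theta(\gamma)f$ for some $\theta\in\Aut(G)$. By Proposition~\ref{prop:splitting}, the $k$ factors are irreducible. Hence $f$ is a product of isometries taking the $i$th factor to the $\sigma(i)$th, for a permutation $\sigma$. Proposition~\ref{prop:recognition} gives $\tau_{\sigma(i)}=\theta\tau_i$. Asymmetry forces $\theta$ and $\sigma$ to be the identity, and Lemma~\ref{lem:models}(ii) gives $p=p'$. The same lemma shows that
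\begin{equation}
\label{eq:isometries}
\operatorname{Isom}(X_p/G,g_p)=G^k/G
\end{equation}
for every $p$, where $G^k$ acts factorwise and $G$ is the diagonal subgroup.

\smallskip
\emph{Continuity of the inverse.} By the definition of the quotient topology, it suffices to consider a convergent sequence $g_\nu\to g$ in $\Rf(M)$. Lift the metrics to $X$. Let $(L_{i,\nu},t_{i,\nu})_i$ and $(L_i',t_i)_i$ be their parameters. The harmonic representatives $\kappa_{i,\nu}$ of $h_i$ converge smoothly to $\kappa_i$. Their pointwise norms are $\sqrt n/t_{i,\nu}$, so $t_{i,\nu}\to t_i$. The product complex structures $J_\nu$, which have K\"ahler forms $\sum_it_{i,\nu}\kappa_{i,\nu}$, therefore converge smoothly to the corresponding structure $J$ for $g$.

Fix $i$, and keep the equivariant Hermitian bundle $\mathcal E_i$ from the proof of Proposition~\ref{prop:classification}. The Green operator of $g$ provides invariant primitives of $\kappa_{i,\nu}-\kappa_i$ that tend to zero. We can thus choose the invariant connections so that $\nabla_\nu\to\nabla$. Let $V_\nu$ and $V$ be the spaces of holomorphic sections of $\mathcal E_i$ for $(J_\nu,\nabla_\nu)$ and $(J,\nabla)$. They consist of the pullbacks of the holomorphic sections of the ample generator on the $i$th de Rham factor. In particular, they all have dimension $m$. By elliptic estimates, orthonormal bases of the $V_\nu$ subconverge smoothly to orthonormal bases of $V$. Hence $V_\nu\to V$.

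Under the identification of the $i$th factor with a model, the $j$th coordinate spans the unique one-dimensional eigenspace of $\rho_i^{-1}(e_j)$ in $V_\nu$, and likewise in $V$. The action on $\mathcal E_i$ is independent of $\nu$, so these lines converge. Choose generators $s_{j,\nu}\to s_j$ for them. After trivializing the fibre of $\mathcal E_i$ at each $x\in X$, the vectors
$$\bigl(s_{1,\nu}(x)^2,\ldots,s_{m,\nu}(x)^2\bigr),\qquad x\in X,$$
span a subspace $\Lambda_\nu\subset\C^m$. It differs from $L_{i,\nu}\otimes\C$ by a complex rescaling of the coordinates. The $s_j$ similarly span a rescaling $\Lambda$ of $L_i'\otimes\C$. Evaluation at $n+1$ points where the limiting vectors are independent shows that $\Lambda_\nu\to\Lambda$. The cross ratios \eqref{eq:cross} therefore converge, which means that $L_{i,\nu}\to L_i'$ in $\Real(\omega_i)$. Thus $\Phi$ is a homeomorphism.

\smallskip
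\emph{The covering and the volume.} Let $U\subset\mathcal P$ be an open set over which the factors have been equivariantly trivialized, and regard the $g_p$, for $p\in U$, as metrics on $M$. By \eqref{eq:isometries}, they all have the same isometry group $\Gamma\subset\Diff(M)$. The map
$$(\Gamma\backslash\Diff(M))\times U\longrightarrow\Rf(M),\qquad([\varphi],p)\longmapsto\varphi^*g_p,$$
is a continuous bijection onto the inverse image of $\Phi(U)$. Its inverse is continuous, because $\Phi^{-1}$ is continuous and $\Diff(M)$ acts properly on metrics \cite{Ebin}. Dividing by the open subgroup $\Diff_0(M)$ gives the product of a discrete set with $U$. Hence $\Tf(M)\to\Mf(M)$ is a covering.

The volume of $g_p$ is a fixed multiple of $(t_1\cdots t_k)^n$. Restricting to its level set gives the assertions for unit volume.
\end{proof}

\section{The auxiliary factors and proof of the main theorem}
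\label{sec:proof-main}

\subsection{A free asymmetric family}

\begin{proposition}[Auxiliary factors]
\label{prop:auxiliary}
Let $L$ be a real generic subspace, and put $k:=1+m(m+3)/2$. There is an asymmetric family of models $X_1=X(L,\operatorname{id}),X_2,\ldots,X_k$ such that $G$ acts freely on their product and $\Real(\omega_i)\cong\R^{n^2}$ for $i\geq2$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:extension} to an oriented matroid of rank one on two elements, whose realization space is a point. This gives a generic $(n+1)$-dimensional subspace $W\subset\R^m$ with $\Real(\omega(W))\cong\R^{n^2}$. Its orthogonal complement has the same dimension and a homeomorphic realization space. The subspaces $W$ and $W^\perp$ have no common tope, because two vectors with the same nowhere vanishing sign vector have positive inner product.

Choose a basis $\eta_1,\ldots,\eta_m$ of $\operatorname{Hom}(G,\{\pm1\})$ that does not contain $\eta$. As $\rho$ runs through the automorphisms with $\eta\circ\rho=\eta_a$, the set $\rho^{-1}\{e_1,\ldots,e_m\}$ takes
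$$\frac{|\mathrm{GL}_{m-1}(\F_2)|}{m!}\geq\frac{2^{(m-2)(m-1)}}{m!}\geq m$$
different values; the last inequality uses $m\geq10$. For each $a$, we can therefore choose $a$ such automorphisms $\rho_{a,1},\ldots,\rho_{a,a}$ for which these sets are distinct. Take as auxiliary factors the models
$$X(W^\perp,\rho_{a,1}),\quad X(W,\rho_{a,1}),\quad X(W,\rho_{a,2}),\quad\ldots,\quad X(W,\rho_{a,a})$$
for $1\leq a\leq m$. There are $\sum_a(a+1)=k-1$ of them.

If $1\neq\gamma\in G$, then $\eta_a(\gamma)=-1$ for some $a$, so $\rho_{a,1}(\gamma)=ce_s$ for some $s$. The sign vector $s$ is not a tope of both $W$ and $W^\perp$. By Lemma~\ref{lem:real-points}, $\gamma$ has no fixed point on at least one of the first two models in the $a$th list. Thus the action on the product is free.

Those two models have disjoint nonempty sets $\mathsf F$. Any other two models in the family have different sets $\mathsf R$. Hence the types are pairwise distinct. Finally, the character $\eta$ occurs once in the family, and $\eta_a$ occurs exactly $a+1$ times. An automorphism of $G$ preserving the set of types must fix every $\eta_a$, so it is the identity.
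\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:mnev} gives an oriented matroid $\omega$ with $\Real(\omega)\simeq K$. For a sufficiently large even $n\geq4$, Lemma~\ref{lem:extension} gives a generic subspace $L\subset\R^{2n+2}$ of dimension $n+1$ such that
$$\Real(\omega(L))\cong\Real(\omega)\times\R^d.$$
Let $M$ be the free quotient of the product supplied by Proposition~\ref{prop:auxiliary}. It is closed, connected and orientable, with fundamental group $(\Z/2)^{2n+2}$. All the realization spaces involved are connected, so Theorem~\ref{thm:moduli} applies and gives
$$\Mf_\unit(M)\cong\Real(\omega)\times\R^N\simeq K$$
for some $N$. Without volume normalization there is one further factor $\R$.

A metric of nonnegative scalar curvature on $M$ lifts to one on $X$, and is Ricci-flat by Proposition~\ref{prop:splitting}. The conditions $\mathrm{Ric}=0$, $\mathrm{Ric}\geq0$ and $\mathrm{scal}\geq0$ therefore define the same space of metrics on $M$.
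\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first assertion, let $K$ be a triangulated presentation complex of the group. For the second, the moduli space just constructed is a simply connected manifold. By Theorem~\ref{thm:moduli}, every component of $\Tf_\unit(M)$ covers it, and hence is homeomorphic to it.
\end{proof}

\begin{remark}
The question answered in \cite{Wei} for the Enriques manifold is undecidable for the manifolds constructed here. Given a finite presentation, enumerate rational matrices with nonzero minors and triangulate their realization spaces. In parallel, search by Tietze transformations for a connected one with the given fundamental group. This search terminates by Theorem~\ref{thm:mnev}, and the rest of the construction is explicit. By the Adian--Rabin theorem \cite{Rabin}, no algorithm decides from the equations of $X$ and the action of $G$ whether $\Mf_\unit(X/G)$ is simply connected.
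\end{remark}

\begin{thebibliography}{99}

\bibitem{AP} K.~A. Adiprasito and A.~Padrol, \emph{The universality theorem for neighborly polytopes}, Combinatorica \textbf{37} (2017); arXiv:1402.7207.

\bibitem{AlldayPuppe} C.~Allday and V.~Puppe, \emph{Cohomological methods in transformation groups}, Cambridge University Press, 1993.

\bibitem{Beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{BPS} S.~Billi, A.~J. Palomino, and A.~Sarti, \emph{Quotients of Calabi--Yau generalized Fermat manifolds and log Enriques varieties}, arXiv:2610.21752.

\bibitem{BLSWZ} A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, and G.~M. Ziegler, \emph{Oriented matroids}, 2nd ed., Cambridge University Press, 1999.

\bibitem{CGH} D.~Crowley, S.~Goette, and T.~Hertl, \emph{Path components of $G_2$-moduli spaces may be non-aspherical}, arXiv:2503.15829.

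\bibitem{Degen} D.~Degen, \emph{On the moduli space of Ricci flat metrics on a K3 surface}, arXiv:2011.13298.

\bibitem{DK} A.~Degtyarev and V.~Kharlamov, \emph{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys \textbf{55} (2000), 735--814.

\bibitem{Ebin} D.~G. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math., vol.~15, Amer. Math. Soc., 1970, pp.~11--40.

\bibitem{Fujiki} A.~Fujiki, \emph{On the de Rham cohomology group of a compact K\"ahler symplectic manifold}, Adv. Stud. Pure Math., vol.~10, 1987, pp.~105--165.

\bibitem{Garcia} K.~Garc\'ia, \emph{Moduli spaces of flat Riemannian metrics on 3- and 4-dimensional closed manifolds}, arXiv:2211.00587.

\bibitem{GSSZ} R.~Gerkmann, M.~Sheng, D.~van Straten, and K.~Zuo, \emph{On the monodromy of the moduli space of Calabi--Yau threefolds coming from eight planes in $\PP^3$}, Math. Ann. \textbf{355} (2013); arXiv:1006.5334.

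\bibitem{Hitchin4} N.~Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. \textbf{9} (1974), 435--441.

\bibitem{HitchinSpinors} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. \textbf{14} (1974), 1--55.

\bibitem{Joyce} D.~D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{KM98} M.~Kapovich and J.~J. Millson, \emph{On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties}, Publ. Math. IH\'ES \textbf{88} (1998), 5--95.

\bibitem{KO} S.~Kobayashi and T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

\bibitem{KollarMori} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Mnev} N.~E. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Topology and geometry---Rohlin Seminar, Lecture Notes in Math., vol.~1346, Springer, 1988, pp.~527--543.

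\bibitem{Rabin} M.~O. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. \textbf{67} (1958), 172--194.

\bibitem{Shor} P.~W. Shor, \emph{Stretchability of pseudolines is NP-hard}, Applied geometry and discrete mathematics, DIMACS Ser., vol.~4, Amer. Math. Soc., 1991, pp.~531--554.

\bibitem{Terasoma} T.~Terasoma, \emph{Complete intersections of hypersurfaces---the Fermat case and the quadric case}, Japan. J. Math. \textbf{14} (1988), 309--384.

\bibitem{TW} W.~Tuschmann and M.~Wiemeler, \emph{On the topology of moduli spaces of non-negatively curved Riemannian metrics}, Math. Ann. \textbf{384} (2022); arXiv:1712.07052.

\bibitem{Uludag} A.~M. Uluda\u{g}, \emph{Smooth finite abelian uniformizations of projective spaces and Calabi--Yau orbifolds}, arXiv:math/0602040.

\bibitem{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

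\bibitem{Wang} M.~Y. Wang, \emph{Parallel spinors and parallel forms}, Ann. Global Anal. Geom. \textbf{7} (1989), 59--68.

\bibitem{Wei} X.~Wei, \emph{The fundamental group of the moduli space of Ricci-flat metrics on an Enriques surface}, arXiv:2611.37239.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
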